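# The nilpotent part of the local Langlands correspondence modulo ℓ as a spectrum of Lefschetz operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a local field of residue characteristic $p$, and let $\ell\neq p$ be a prime. We show that Vignéras' correspondence modulo $\ell$ for $\mathrm{GL}_n(K)$, nilpotent operator included, can be read off from the joint spectrum of $\mathrm{GL}_n(K)$, the Weil group and a Lefschetz operator on the cohomology of a tower of local shtukas. There is no restriction on $\ell$ or on the representation.

**Contents.** 1. Main theorem. 2. Parameters and Hecke operators. 3. Eisenstein series. 4. Proof of the main theorem.

## 1 Main theorem

Let $K$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$, and let $W$ be its Weil group. Let $\ell\ne p$ be a prime, put $k=\overline{\mathbb F}_\ell$, and fix a square root of $q$. We write $G=\mathrm{GL}_n(K)$, $\hat G=\mathrm{GL}_n$, and $V$ for the standard representation of $\hat G$.

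Let $(\mathrm{Sht}_H)_{H\subset G}$ be the tower which classifies modifications between two trivial bundles of rank $n$ at a fixed point of the Fargues–Fontaine curve. Each representation $U$ of $\hat G$ defines a Satake sheaf $\mathcal S_U$ on it [FS, IX.3]. Taking the regular representation, we get a smooth representation of $G$,
$$\mathbb H:=\varinjlim_{H,\ U\subset k[\hat G]}H^*_c(\mathrm{Sht}_H,\mathcal S_U).$$

Since $k[\hat G]\otimes V\simeq k[\hat G]^{n}$, an operator on the Hecke functor attached to $V$ yields an $n\times n$ matrix of operators on $\mathbb H$. This applies to the elements of $W$. It also applies to the *Lefschetz operator* $\mathbf L$, the cup-product with the Chern class of the tautological line bundle. All the entries commute, so the polynomial ring $S$ in these entries acts on $\mathbb H$.

By a *pair* $\xi=(\sigma,L)$ we mean a smooth semisimple representation $\sigma:W\to \mathrm{GL}_n(k)$ together with a morphism $L:\sigma\to\sigma(1)$, not assumed nilpotent. A pair defines a character $k_\xi$ of $S$. In the next statement the grading is ignored.

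**Theorem.** *Let $\pi$ be any irreducible smooth $k$-representation of $G$, and let $\xi$ be a pair. Then $\pi^\vee\otimes k_\xi$ is a subquotient of $\mathbb H$ if and only if $\xi$ lies in the closure of the conjugacy class of $(\sigma^{\rm ss}(\pi),L(\pi))$.*

Here $(\sigma^{\rm ss}(\pi),L(\pi))$ is the transpose of the Weil–Deligne representation which Vignéras attaches to $\pi$ in [V3, 1.8], taken in the unitary normalization. Thus there is a unique maximal conjugacy class of pairs occurring together with $\pi^\vee$, and it is Vignéras' parameter.

For example, let $n=2$, let $\ell$ be odd and let $q\equiv-1$ modulo $\ell$. For $\sigma=\chi\oplus\chi(1)$, the operators $L$ form a plane. The two characters of $G$ with semisimple parameter $\sigma$ correspond to the two axes, and the cuspidal representation corresponds to the origin. Nothing occurs off the axes.

The problem of finding $L(\pi)$ in geometry was raised by Dat, who introduced the Lefschetz operator for this purpose and treated elliptic $\ell$-adic representations [D1]. Modulo $\ell$, he obtained $L(\pi)$ from the Lubin–Tate tower for *elliptic unipotent* $\pi$ in two cases: when $q$ has order $n$ modulo $\ell$ [D2], and when $q\equiv1$ and $\ell>n$ [D3]. The semisimple part is realized in [D4] for elliptic $\pi$, and by the excursion operators of [FS] in general. Our theorem removes the congruence, unipotence and ellipticity hypotheses. To do so we leave the Lubin–Tate tower, where a non-elliptic $\pi$ contributes zero to the Euler characteristic [D4]. We make no claim about Dat's complexes $R_\pi$ themselves.

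The use of the regular representation goes back to Drinfeld and Lafforgue–Zhu [LZ]. The idea that such degree two operators measure singular support is due to Arinkin and Gaitsgory [AG]; see [GLR] for unramified automorphic functions in characteristic zero. We assume no case of the categorical conjecture of [FS].

Let us describe the proof. Section 2 establishes two geometric properties of $\mathbf L$. First, it vanishes on the Whittaker sheaf. By the theory of derivatives, this gives the "only if" part. Second, its commutator with a moving Hecke functor is given by the class of a point of the curve.

For the "if" part we must show that certain polynomials in the entries of $\mathbf L$ are not nilpotent modulo $\ell$. This is done in section 3, on Eisenstein series of integral supercuspidal representations. The commutation relation turns Lefschetz operators into fundamental classes in Galois cohomology, at the cost of factorials. We prove that the same factorials divide every class obtained in this way, so they cancel. This computation works only near very unstable bundles. We reach those from the trivial bundle with denominators of logarithmic valuation, which are harmless. Section 4 assembles the pieces.

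## 2 Parameters and Hecke operators

### 2.1 Parametrization

**2.1.1** *A reminder on multisegments.* Put $\nu=|\det|$. A segment is a sequence $\Delta=(\rho\nu^a,\dots,\rho\nu^b)$ with $\rho$ a supercuspidal $k$-representation. Its *line* is the set $\rho\nu^{\mathbb Z}$. For a multisegment $\mathfrak m=\sum\Delta_i$, let $\mathrm I(\mathfrak m)$ be the normalized induction of the Zelevinski representations $Z(\Delta_i)$. Let $l_j$ be the sum of the degrees of the $\rho$'s over the segments of length at least $j$.

**Fact** ([V2, V], [MS, §§7–9]).

1. *$\mathrm I(\mathfrak m)$ has a distinguished irreducible subquotient $Z(\mathfrak m)$. The map $\mathfrak m\mapsto Z(\mathfrak m)$ is a bijection onto the irreducible representations, and $Z(\mathfrak m)^\vee=Z(\mathfrak m^\vee)$.*
2. *If the segments lie on pairwise distinct lines, $\mathrm I(\mathfrak m)$ is irreducible.*
3. *The iterated derivative of $Z(\mathfrak m)$ of orders $l_1,\dots,l_j$ is non-zero. Its supercuspidal support is obtained from $\mathfrak m$ by deleting the last $j$ terms of each segment.*

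Each $\rho$ lifts to an $\ell$-adic cuspidal representation [V1, III.5.10]. The parameter of such a lift has irreducible reduction $\tau$, and $\rho\mapsto\tau$ is a bijection [V3, 1.6]. To $\Delta$ we attach $\tau(a)\oplus\dots\oplus\tau(b)$, with $L$ mapping $\tau(i)$ identically to $\tau(i-1)$ for $i>a$ and killing $\tau(a)$. Summing over the segments gives a pair $\xi(\mathfrak m)$. For $\pi=Z(\mathfrak m)$, this pair is $(\sigma^{\rm ss}(\pi),L(\pi))$.

**2.1.2** *Degenerations.* Write $\sigma_\tau$ for the $\tau$-isotypic part of $\sigma$, and consider the conditions
$$\operatorname{rk}(L^j|\sigma_\tau)\le\operatorname{rk}\big(L(\pi)^j|\sigma^{\rm ss}(\pi)_\tau\big)\quad\text{for all irreducible }\tau\text{ and all }j\ge0.\tag{1}$$
They force $\sigma\simeq\sigma^{\rm ss}(\pi)$ and $L$ nilpotent. For fixed $\sigma$, nilpotent operators $L$ are nilpotent representations of a union of cyclic quivers, whose orbit closures are described by the ranks of paths [K]. Hence (1) implies that $(\sigma,L)$ lies in the closure of the class of $(\sigma^{\rm ss}(\pi),L(\pi))$.

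### 2.2 The cohomology and its operators

**2.2.1** *Context and notation.* Let $C$ be a completed algebraic closure of $K$. Put $X=\mathrm{Div}^1\times\operatorname{Spd}C$, and let $x\in X$ be the tautological point. Let $\mathcal D$ be the derived $\infty$-category of étale sheaves on $\mathrm{Bun}_n$. It is unchanged by base change to $C$ [FS, V.2.3]. Representations of $G$ are viewed in $\mathcal D$ through extension by zero.

The coefficients are either $k$, or the ring of integers $\Lambda\ni\sqrt q$ of a finite extension of $\widehat{\mathbb Q_\ell^{\rm nr}}$, with uniformizer $\varpi$. Over $\Lambda$ we use the limit of the categories with coefficients $\Lambda/\varpi^r$. A morphism is then divisible by $\varpi^r$ exactly when it vanishes modulo $\varpi^r$. Algebraic representations are finite free over the coefficients.

We use the following results of Fargues and Scholze.

(a) For a finite set $I$ and a representation $U$ of $\hat G^I$, there is a Hecke functor $\mathcal T_U$ from $\mathcal D$ to sheaves on $\mathrm{Bun}_n\times X^I$, compatible with fusion. It takes values in the *full* subcategory of sheaves coming from $\mathrm{Bun}_n\times BW^I$ [FS, IV.7.2, IX.2]. We write $T_U$ for its fibre at $(x,\dots,x)$.

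(b) These functors extend to an action $*$ on $\mathcal D$ of the perfect complexes on the stack $\mathrm{Par}$ of parameters [FS, X.0.1]. For products of general linear groups this holds for every $\ell\neq p$.

(c) Excursion operators act on an irreducible representation through its usual semisimple parameter. They are compatible with parabolic induction. On a non-semistable stratum they act through restriction to a proper Levi subgroup [FS, IX.7.2–4].

We put $\mathcal T=\mathcal T_V$, $T=T_V$ and $\mathcal T^I=\mathcal T_{V^{\boxtimes I}}$. Our convention is that of the Lubin–Tate tower. The functor $\mathcal T$ pulls back from $\mathcal E$ and pushes forward to $\mathcal E'$ along the stack of inclusions $\mathcal E\subset\mathcal E'$ of colength one, and then applies $[n-1](\frac{n-1}2)$.

**2.2.2** *The Lefschetz operator.* The Chern class of the line bundle $\mathcal E'/\mathcal E$ defines a morphism $\mathcal T\to\mathcal T[2](1)$. We trivialize Tate twists at $x$ and denote its fibre by $\mathbf L:T\to T[2]$. It satisfies $\mathbf Lw=|w|\,w\mathbf L$ for $w\in W$.

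Under the isomorphism $TT_U\simeq T_UT$, we have
$$\mathbf L_{T_UA}=T_U(\mathbf L_A).\tag{2}$$
Indeed, both sides are fibres of morphisms over $X^2$ which agree off the diagonal. By (a) these morphisms come from $BW^2$, where all geometric points become isomorphic. The same identity holds for $w\in W$. So on $T^a=T_{V^{\otimes a}}$, operators attached to different tensor factors commute, and the symmetric group permutes them.

**2.2.3** *The regular representation.* Put $\mathbb T=\varinjlim_{U\subset k[\hat G]}T_U$. The tensor identity gives $\mathbb TT_U\simeq\mathbb T\otimes_kU$, naturally in $U$. Hence $\mathbf L$ and each $w\in W$ define matrices with entries in $\operatorname{End}^*(\mathbb T)$. These entries commute, by 2.2.2 with $a=2$. This defines the action of $S$.

The matrix of $(w_i)\in W^I$ on $\mathbb TT_U$ has entries in the image of $S$. This is clear for tensor products of copies of $V$ and $V^\vee$, and it passes to sums and subquotients. Therefore *excursion operators act on $\mathbb TA$ through $S$*.

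Let $\mathbb H(A)$ be the total cohomology of the stalk of $\mathbb TA$ at the trivial bundle. Then $\mathbb H=\mathbb H(C_c^\infty(G))$, with $G$ acting through its second action on $C_c^\infty(G)$.

Suppose that $A$ is compactly induced from a character of an increasing union of pro-$p$-groups. Then $A$ is a filtered colimit of direct summands of $C_c^\infty(G)$. So $-\otimes_GA$ is exact, and $\mathbb H(A)=\mathbb H\otimes_GA$. In particular, for $H$ open and pro-$p$, we have $\mathbb H^H=\mathbb H(\operatorname{ind}_H^Gk)$. The unit $\mathrm{Id}\to\mathbb T$, applied to the characteristic function of $H$, gives an element $\mathbf 1_H\in\mathbb H^H$.

**2.2.4** *Covariants.* A *covariant* of degree $a$ with values in $U$ is a finite sum $F$ of composites
$$\mathrm{Id}\xrightarrow{\ \rm coev\ }T_{\operatorname{End}(V^{\otimes u})}\xrightarrow{\ y_1\otimes\dots\otimes y_u\ }T_{\operatorname{End}(V^{\otimes u})}[2a]\xrightarrow{\ \alpha\ }T_U[2a].$$
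Here $\alpha$ is a map of $\hat G$-modules, exactly $a$ of the $y_j$ equal $\mathbf L$, and the others lie in $W$. We regard this presentation as part of the datum. Substituting $\sigma(w)$ for $w$ and $L$ for $\mathbf L$ in $\sum\alpha(y_1\otimes\dots\otimes y_u)$ defines the *value* $F(\sigma,L)\in U$. By (2), the iterate $F^t:\mathrm{Id}\to T_{U^{\otimes t}}[2at]$ is a covariant, with value $F(\sigma,L)^{\otimes t}$.

**Lemma.** *Let $f\in S$ be homogeneous with $f\mathbf 1_H=0$. There is a covariant $F$ over $\Lambda$, with values in a saturated submodule $U\subset\Lambda[\hat G]$, whose reduction vanishes on $\operatorname{ind}_H^Gk$ and has value $g\mapsto f(g^{-1}\xi g)$ at every pair $\xi$.*

*Proof.* A monomial of $f$ is a matrix entry of some $y_1\otimes\dots\otimes y_u$. Its composite with the unit $\mathrm{Id}\to\mathbb T$ has the form above, where $\alpha$ sends an endomorphism $z$ to the corresponding entry of $g^{-1}zg$. This $\alpha$ is defined over $\mathbb Z$, and we lift the coefficients of $f$ to $\Lambda$. By assumption, the resulting map $\operatorname{ind}_H^Gk\to\mathbb T(\operatorname{ind}_H^Gk)[2a]$ is zero. Its source is compact, so it already vanishes for some finite $U$. ∎

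### 2.3 Two properties of the Lefschetz operator

Let $\mathbb B$ be the Banach–Colmez space of sections of $\mathcal O(x)$. It is a perfectoid open disc, and evaluation at $x$ makes it a $K$-torsor over $\mathbb A^1$. Moreover $X=(\mathbb B\setminus0)/K^\times$ [FS, II.2.2–4].

**2.3.1** *The Whittaker sheaf.* Let $N\subset G$ be the upper unipotent subgroup, $\psi$ a generic character of $N$, and $\mathcal W_n=\operatorname{ind}_N^G\psi$. The next argument follows the geometric Casselman–Shalika formula [FGV].

**Proposition.** *The operator $\mathbf L$ vanishes on $T\mathcal W_n$.*

*Proof.* The stack $BN$ classifies flags $\mathcal E_\bullet$ whose graded pieces are identified with $\mathcal O$. Up to shift, $T\mathcal W_n$ is the $!$-pushforward of the local system $\psi$ along $[\mathbb P^{n-1}/N]\to\mathrm{Bun}_n$.

Stratify $\mathbb P^{n-1}$ by the Bruhat cells $\mathbb A^{i-1}$, for $1\le i\le n$. On the $i$-th cell, the saturated flag $\mathcal E'_\bullet$ has graded pieces $\mathcal O$, except for $\mathcal O(x)$ in position $i$. There $\mathcal E'/\mathcal E=\mathcal O(x)/\mathcal O$ is equivariantly trivial. So it suffices to show that only the open cell contributes.

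Let $i<n$, and push forward first to the stack of such flags $\mathcal E'_\bullet$. A geometric fibre is the affine space $\mathbb A^{n-i}$ of maps $\mathcal E'/\mathcal E'_{i-1}\to\mathcal O(x)/\mathcal O$ which extend the canonical one on $\mathcal E'_i/\mathcal E'_{i-1}$. The local system $\psi$ is a product of local systems attached to the $K$-torsors of splittings of the $\mathcal E_{j+1}/\mathcal E_{j-1}$. For $j\ne i$, this torsor is constant on the fibre.

For $j=i$, the torsor is pulled back from the affine line of restrictions of our maps to $\mathcal E'_{i+1}/\mathcal E'_{i-1}$. Its total space over that line is the space of splittings of
$$0\to\mathcal O(x)\to\mathcal E'_{i+1}/\mathcal E'_{i-1}\to\mathcal O\to0.$$
So it is isomorphic to $\mathbb B\to\mathbb A^1$. The group $K$ acts trivially on $R\Gamma_c(\mathbb B,k)=k[-2]$, so the coinvariants for a non-trivial character vanish. Hence the fibre has no compactly supported cohomology. ∎

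**2.3.2** *The class of a point.* For $y\in X$, the canonical section of the line $\mathcal O(y)|_x$ vanishes exactly at $y=x$. Let $\kappa\in H^2_x(X,\Lambda)$ be its Chern class with supports.

**Lemma.** *The class $\kappa$ generates $H_x^2(X,\Lambda)\simeq\Lambda$. Its image $\omega$ generates $H^2(X,\Lambda(1))=H^2(W,\Lambda(1))\simeq\Lambda$.*

*Proof.* The space $X$ is proper and cohomologically smooth of dimension one [FS, II.1.21]. So $H^2_x(X,\Lambda)$ is free of rank one. On $\mathbb B\setminus0$, our section is the evaluation map to $\mathbb A^1$. Let $\mathfrak p\subset K$ be the maximal ideal. Then $\mathbb B/\mathfrak p\to\mathbb A^1$ is étale, and pullback along the pro-$p$ torsor $\mathbb B\to\mathbb B/\mathfrak p$ is split injective on cohomology. Hence the pullback of $\kappa$ is non-zero modulo $\varpi$ along $1+\mathfrak p$. This proves the first assertion.

The dualizing complex of $X$ is $\chi[2]$ for a character $\chi$ of $W$ [FS, IV.7.3]. The composite of $H^2_x(X,\chi)\to H^2(X,\chi)=H^2(W,\chi)$ with the trace is an isomorphism onto $\Lambda$. Since $H^2(W,\chi)=\chi(-1)_W$, we get $\chi=\Lambda(1)$ and the second assertion. ∎

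Let $\mathcal F$ be a complex on a stack over $X$, and $v$ an endomorphism of $\mathcal F|_x$. We put
$$\kappa(v):\ \mathcal F\to\mathcal F\otimes\Lambda_x\xrightarrow{\ v\ }\mathcal F\otimes\Lambda_x\xrightarrow{1\otimes\kappa}\mathcal F[2].$$

**2.3.3** *A commutation relation.* Identity (2) fails when the second leg moves. The defect is an analogue of the degenerate affine Hecke relation in Springer theory. Let $\mathsf s$ be the flip of $V\otimes V$.

**Proposition.** *Under the fusion isomorphism $\mathcal TT\simeq T\mathcal T$, we have*
$$\mathcal T(\mathbf L_A)-\mathbf L_{\mathcal TA}=\pm\kappa(\mathsf s),$$
*with a universal sign. This holds at the level of kernels, hence also with parameters.*

*Proof.* Let $\mathcal Z$ classify a point $y\in X$ and an inclusion $\mathcal E\subset\mathcal E'$ whose determinant has divisor $x+y$. Let $f_1:\mathcal Z_1\to\mathcal Z$ classify an intermediate bundle $\mathcal E_1$ obtained from $\mathcal E$ by a modification of length one at $x$. Define $f_2:\mathcal Z_2\to\mathcal Z$ and $\mathcal E_2$ in the same way with $y$.

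Up to shift and twist, $f_{1*}\Lambda$ and $f_{2*}\Lambda$ are the kernels of $\mathcal TT$ and $T\mathcal T$. The two operators to be compared are the Chern classes of $\mathcal N_1=\mathcal E_1/\mathcal E$ and $\mathcal N_2=\mathcal E'/\mathcal E_2$. The stacks $\mathcal Z_1$ and $\mathcal Z_2$ have the same fibre $\mathcal Z_x$ over $y=x$. It embeds diagonally in $\tilde{\mathcal Z}=\mathcal Z_1\times_{\mathcal Z}\mathcal Z_2$.

Let $\mathcal Z_e\subset\mathcal Z_x$ be the locus where $\mathcal E'\subset\mathcal E(x)$. It is cohomologically smooth of codimension two in $\mathcal Z_2$. The projection $\mathrm{pr}_2:\tilde{\mathcal Z}\to\mathcal Z_2$ is a $\mathbb P^1$-bundle over $\mathcal Z_e$ and an isomorphism elsewhere. So there is a triangle
$$\Lambda\to\mathrm{pr}_{2*}\Lambda\to\Lambda_{\mathcal Z_e}[-2].$$
It splits, because $H^3_{\mathcal Z_e}(\mathcal Z_2,\Lambda)=0$ by purity. Let $\mathrm{rt}$ be a retraction, and put $\phi=\mathrm{rt}\circ\mathrm{pr}_1^*:f_{1*}\Lambda\to f_{2*}\Lambda$.

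The map $\phi$ is the identity over $y\neq x$. Two maps with this property differ by an element coming from $\operatorname{Ext}^{-2}(\mathcal S_{V\otimes V},\mathcal S_{V\otimes V})$, and this group vanishes by perversity. So $\phi$ is the fusion isomorphism up to sign, and $\phi|_x=\pm\mathsf s$.

Now
$$c_1(\mathcal N_2)\phi-\phi\, c_1(\mathcal N_1)=\mathrm{rt}\circ c_1(\mathcal N_2\otimes\mathcal N_1^{-1})\circ\mathrm{pr}_1^*.$$
On $\tilde{\mathcal Z}$, the natural map $\mathcal N_1\to\mathcal N_2$ vanishes exactly where $\mathcal E_1=\mathcal E_2$, that is, on $\mathcal Z_x$. So the middle class factors through $\Lambda_{\mathcal Z_x}$. The right-hand side is therefore restriction to $\mathcal Z_x$, followed by a class in $H^2_{\mathcal Z_x}(\mathcal Z_2,\Lambda)$.

By purity, this class is a locally constant multiple of $\kappa$, so we may compute it outside $\mathcal Z_e$. There $\mathcal E'/\mathcal E$ is invertible on the divisor $x+y$. Hence $\mathcal N_2\otimes\mathcal N_1^{-1}$ is $\mathcal O(y)|_x$ with its canonical section, and the class is $\kappa$. Composing with $\phi^{-1}$ finishes the proof. ∎

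## 3 Eisenstein series

### 3.1 Hecke operators on Eisenstein series

**3.1.1** *A filtration.* Let $P$ be the standard parabolic subgroup with Levi subgroup $M=\prod_{c=1}^m\mathrm{GL}_{n_c}$. Let $\mathrm{Eis}$ be pullback along $\mathrm{Bun}_P\to\mathrm{Bun}_M$, followed by $!$-pushforward to $\mathrm{Bun}_n$ (see [HHS]). This functor is transitive. On representations of $M(K)$ it is unnormalized induction.

For a representation $U$ of $\hat G^I$ and $\mu\in\mathbb Z^m$, let $U_\mu$ be the weight space of the diagonal copy of the centre of $\hat M$. Let $e_1,\dots,e_m$ be the standard basis of $\mathbb Z^m$, and put
$$h(\mu)=\sum_c(\mu_1+\dots+\mu_c),\qquad d_c=\sum_{c'<c}n_{c'}-\sum_{c'>c}n_{c'}.$$
We write $\mathcal T'$ for the Hecke functors of $M$, modified by $[\langle d,\mu\rangle](\langle d,\mu\rangle/2)$ on each leg of central weight $\mu$.

The following lemma is in the spirit of Braverman–Gaitsgory [BG]. For Borel subgroups, see Hamann [H].

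**Lemma.** *The object $\mathcal T_U\mathrm{Eis}(B)$ has a finite increasing filtration, natural in $B$, $U$ and $I$, whose $i$-th graded piece is*
$$\bigoplus_{h(\mu)=i}\mathrm{Eis}(\mathcal T'_{U_\mu}B).$$
*For $U=V$, the operator $\mathbf L$ preserves the filtration and induces the Lefschetz operators of the factors of $M$.*

*Proof.* By base change, $\mathcal T_U\mathrm{Eis}(B)$ is a pushforward from the stack classifying a flag $\mathcal E_\bullet$ and a modification $\mathcal E'$ of $\mathcal E$. Stratify this stack by the difference $\mu$ between the degrees of $\operatorname{gr}\mathcal E'_\bullet$ and of $\operatorname{gr}\mathcal E_\bullet$, where $\mathcal E'_\bullet$ is the saturated flag. The strata are open and closed parts of the Hecke stack of $P$, and the locus $h(\mu)\le i$ is open [FS, VI.3.1]. This gives the filtration.

On a stratum, push forward first along the map which remembers $\mathcal E'_\bullet$ and the modification of graded bundles. The pullback of $B$ factors through this map. The Satake sheaf becomes its constant term, which descends to the Hecke stack of $M$ by [FS, VI.4.1]. The shifted constant term is compatible with fusion, and corresponds to restriction to $\hat M$ up to a central Tate twist [FS, VI.7.13, VI.9.6, IX.7].

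The shift and twist can be read off from $U=V$. On the stratum $e_c$, our map has affine fibres of dimension $\sum_{c'>c}n_{c'}$, which gives $[d_c](d_c/2)$. On that stratum $\mathcal E'/\mathcal E=\operatorname{gr}_c\mathcal E'/\operatorname{gr}_c\mathcal E$, which gives the last assertion. ∎

**3.1.2** *The objects attached to a multisegment.* Fix $\mathfrak m$. For $\Lambda$ large enough, we lift each segment to a segment of cuspidal $\Lambda$-lattices. After twisting by unramified characters congruent to $1$, we may assume that the lifted segments lie on distinct lines.

List their terms as $\rho_1,\dots,\rho_m$, one segment after another, each in order of *decreasing* exponent. This determines $M$. Let $\tau_c$ be a lattice in the parameter of $\rho_c$, and put $\tilde\sigma=\bigoplus\tau_c$.

Call $c$ *linked* if $\rho_c$ and $\rho_{c+1}$ belong to the same segment. In that case we take $\tau_{c+1}=\tau_c(-1)$, and we let $E_c\in\operatorname{End}(V)$ be the identity map $\tau_c\to\tau_{c+1}$. Then
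$$\tilde\xi=\Big(\tilde\sigma,\sum_{c\text{ linked}}E_c\Big)$$
lifts $\xi(\mathfrak m)$. After inverting $\ell$, the $\tau_c$ are pairwise non-isomorphic, and $\tau_{c'}\simeq\tau_c(-1)$ only if $c'=c+1$. From now on, $W^I$ acts on representations of $\hat M^I$ through $\tilde\sigma$.

The next lemma is a form of the known results on irreducible parameters [ALB, Z].

**Lemma.** *For $\lambda\in\mathbb Z^m$, there are objects $B_\lambda$ and $J_\lambda$ on $\mathrm{Bun}_M$, supported on the semistable locus of degree $\lambda$, such that:*

1. *$\mathrm{Eis}(B_0)=\rho_1\times\dots\times\rho_m$;*
2. *$\mathcal T'_UB_\lambda\simeq\bigoplus_\mu B_{\lambda+\mu}\boxtimes U_\mu$, naturally in $I$ and in the representation $U$ of $\hat M^I$;*
3. *$R\operatorname{Hom}(B_\lambda,J_\lambda)=\Lambda$.*

*Up to shift, $B_\lambda$ is an exterior product of objects $B^c_{\lambda_c}$ of the same kind for the factors of $M$.*

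*Proof.* We work modulo $\varpi^r$, compatibly in $r$. Put $B_0=\delta_P^{1/2}(\rho_1\boxtimes\dots\boxtimes\rho_m)$.

An irreducible $k$-representation of $W$ is multiplicity free on the prime-to-$\ell$ inertia subgroup. By Clifford theory, the parameters with the same restriction to that subgroup are the $\operatorname{Ind}_{W'}^W(\eta\otimes\chi)$. Here $W'$ and $\eta$ are fixed, and $\chi$ is a character trivial on prime-to-$\ell$ inertia. Hence $B_0$ lives on a component $\operatorname{Spec}R\times B\mathbb G_m^m$ of the stack of parameters of $M$, which meets no proper Levi subgroup.

Let $J_0$ be the summand, attached to this component, of the smooth induction of a generic character. Put
$$B_\lambda=\mathcal O(\lambda)*B_0[\langle d,\lambda\rangle],\qquad J_\lambda=\mathcal O(\lambda)*J_0[\langle d,\lambda\rangle].$$
The line bundle $\mathcal O(\pm e_c)$ is a summand of the $c$-th tautological bundle or of its dual. So these objects have degree $\lambda$. They have semistable support by (c). Since $\mathcal O(\lambda)$ acts invertibly, point 3 is the existence and uniqueness of Whittaker models.

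The complex $R\operatorname{End}(B_0)$ has no negative cohomology, and its $H^0$ consists of scalars. So the algebra map $R\to R\operatorname{End}(B_0)$ factors canonically through the scalars. By (c), it does so through the parameter of $B_0$. Hence a perfect complex acts on $B_0$ through its graded fibre at this parameter, and the twist in $\mathcal T'$ cancels $\delta_P^{1/2}$. In the absence of negative extensions, a $W^I$-equivariant structure is determined by the action of the individual elements. This proves point 2.

Finally, up to shift, a suitable $T_UB_0$ is a sum of copies of $B_\lambda$, and also a sum of copies of the exterior product. Both objects have local endomorphism rings, so they are isomorphic. ∎

Put $A_\lambda=\mathrm{Eis}(B_\lambda)$. The two lemmas give
$$\operatorname{gr}\mathcal T_UA_\lambda\simeq\bigoplus_\mu A_{\lambda+\mu}\boxtimes U_\mu.\tag{3}$$

### 3.2 Divisibility of covariants

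**3.2.1** *A fibre functor.* Call $\lambda$ *regular* if $\lambda_1/n_1<\dots<\lambda_m/n_m$.

**Lemma.** *For regular $b$, there is an exact $\Lambda$-linear functor $\Phi:\mathcal D\to D(\Lambda)$ with $\Phi(A_b)=\Lambda$ and $\Phi(A_\lambda)=0$ for all regular $\lambda\ne b$.*

*Proof.* For regular $\lambda$, the preimage in $\mathrm{Bun}_P$ of the semistable locus of degree $\lambda$ is the smooth chart of [FS, V.3.7]. It is attached to the stratum $i_\lambda$ of $\mathrm{Bun}_n$ with slopes $\lambda_c/n_c$. On this chart, pushforward to $\mathrm{Bun}_M$ agrees with restriction to the split locus [FS, V.4.2]. By adjunction,
$$R\operatorname{Hom}(A_\lambda,\mathcal F)=R\operatorname{Hom}(B_\lambda,i_\lambda^*\mathcal F\otimes\chi_\lambda)$$
for an invertible object $\chi_\lambda$. Distinct regular $\lambda$ give distinct strata. So we may take for $\Phi$ the dual of $R\operatorname{Hom}(-,i_{b!}(J_b\otimes\chi_b^{-1}))$. ∎

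We apply $\Phi$ to $W^I$-equivariant objects by viewing $W$ as a discrete group. If $\lambda+\mu$ is regular for all weights $\mu$ of $U$, then (3) gives natural equivariant isomorphisms
$$\Phi(\mathcal T_UA_\lambda)\simeq U_{b-\lambda}.\tag{4}$$

**3.2.2** *A two-dimensional complex.* By Iwasawa's splitting of the tame quotient, there are lifts $w_0,w_1\in W$ of Frobenius and of a generator of tame inertia such that $w_0w_1w_0^{-1}=w_1^q$. Let $\Sigma\to BW$ be a finite two-dimensional simplicial set realizing this presentation. It is a classifying space for $\mathbb Z[1/q]\rtimes\mathbb Z$. Comparing Hochschild–Serre sequences gives
$$H^2(\Sigma,\Lambda(1))=H^2(W,\Lambda(1))=\Lambda\omega.$$

The product $\Sigma^a$ has dimension $2a$. In a non-degenerate $2a$-simplex, each of the $a$ components is non-degenerate in exactly two of the $2a$ directions, and these pairs of directions are disjoint. The components are therefore distinct. So *the symmetric group acts freely on the non-degenerate $2a$-simplices*.

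**3.2.3 Proposition.** *Let $F$ be a covariant over $\Lambda$ of degree $a$ with values in $U$. Assume that $\lambda+\mu$ is regular for every weight $\mu$ of $V^{\otimes a}\otimes U'$, whenever $U'$ is trivial, or $U$, or one of the $\operatorname{End}(V^{\otimes u})$ occurring in $F$. If $F_{A_\lambda}$ is divisible by $\varpi^r$, then so is $F(\tilde\xi)$.*

*Proof.* Write $F(\tilde\sigma,\sum t_cE_c)=\sum_\beta t^\beta F_\beta$, where $\beta=(\beta_c)$ is indexed by the linked $c$ and has sum $a$. The vector $F_\beta\in U$ has weight $\bar\beta=\sum\beta_c(e_{c+1}-e_c)$. We fix $\beta$ and show that $\varpi^r$ divides $F_\beta$.

Choose a set $I=\bigsqcup I_c$ with $|I_c|=\beta_c$, and write $c(i)=c$ for $i\in I_c$. Let $\mathfrak S$ be the product of the symmetric groups of the $I_c$. Put
$$\theta=\boxtimes_{i\in I}\tau_{c(i)+1},\qquad b=\lambda+\sum\beta_ce_{c+1}.$$
With $\Phi$ attached to $b$, formula (4) gives local systems on $\Sigma^I$,
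$$Y(U'):=\Phi(\mathcal T^IT_{U'}A_\lambda)=(V^{\boxtimes I}\otimes U')_{b-\lambda}.$$
We have an inclusion $\iota:\theta\to Y(\Lambda)$ and a projection
$$\mathrm{pr}:Y(U)\to(\boxtimes_i\tau_{c(i)})\otimes U_{\bar\beta}=\theta\otimes\Lambda(1)^{\boxtimes I}\otimes U_{\bar\beta}.$$
For *any* morphism $g:A_\lambda\to T_UA_\lambda[2a]$, define
$$\vartheta(g)=\operatorname{tr}_\theta\big(\mathrm{pr}\circ\Phi\mathcal T^I(g)\circ\iota\big)\in H^{2a}(\Sigma^I,\Lambda(1)^{\boxtimes I})\otimes U_{\bar\beta}=U_{\bar\beta}.$$
The map $\vartheta$ is $\Lambda$-linear, and $U_{\bar\beta}$ is torsion free. So it suffices to prove that
$$\vartheta(g)\in|\mathfrak S|\,U_{\bar\beta}\ \text{ for all }g,\qquad\text{and}\qquad\vartheta(F_{A_\lambda})=\pm|\mathfrak S|\,F_\beta.$$

*Step 1: divisibility of $\vartheta$.* Let $\mathcal V$ be the universal representation on $\mathrm{Par}$. Let $\mathcal C$ be the normalized cochain complex of $\Sigma^I$ with coefficients in $\theta^\vee\otimes\mathcal V^{\boxtimes I}$. It carries an action of $\mathfrak S$. Let $\mathcal C^{\mathfrak S}$ be the subcomplex of termwise invariants.

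The terms of both complexes are vector bundles attached to representations of $\hat G$, all of whose weights are weights of $V^{\otimes a}$. Apply (4) to each term. We find that $\Phi(\mathcal C*T_{U'}A_\lambda)$ is the cochain complex of $\theta^\vee\otimes Y(U')$, and that $\Phi(\mathcal C^{\mathfrak S}*T_{U'}A_\lambda)$ is its subcomplex of invariant cochains.

The morphism $g$ induces a natural transformation
$$\Phi(-*A_\lambda)\to\Phi(-*T_UA_\lambda)[2a]$$
of functors on perfect complexes. We evaluate it on $\mathcal C^{\mathfrak S}\to\mathcal C$. Since $\iota$ is an invariant $0$-cocycle, $\Phi\mathcal T^I(g)\circ\iota$ is represented by an invariant $2a$-cochain. The same is then true of $\vartheta(g)$.

By 3.2.2, an invariant $2a$-cochain is the sum of the $\mathfrak S$-translates of some $2a$-cochain, which is automatically a cocycle. As $\omega$ has even degree, $\mathfrak S$ acts trivially on $H^{2a}(\Sigma^I,\Lambda(1)^{\boxtimes I})$. Hence $|\mathfrak S|$ divides $\vartheta(g)$.

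*Step 2: the image of one Lefschetz operator.* Let $U'=\operatorname{End}(V^{\otimes u})$ occur in $F$. Write $U'=V\otimes U''$, where $V$ is the $j$-th factor, and let $\mathbf L_j$ be the Lefschetz operator of that factor. Put $Y=Y(U')$ and $A'=\mathcal T^IT_{U''}A_\lambda$. Moving this factor across the legs $i\in I$ with Proposition 2.3.3, we get
$$\mathcal T^I(\mathbf L_j)=\mathbf L_{A'}\pm\sum_{i\in I}\kappa_i(\mathsf s_{ij}).$$
Each $\kappa_i(\mathsf s_{ij})$ preserves the filtration of Lemma 3.1.1, and acts on the graded pieces (3) through their second factors. So $\Phi$ takes it to the morphism $\kappa_i(\mathsf s_{ij}):Y\to Y[2]$.

We claim that $\Phi(\mathbf L_{A'})\in\operatorname{Ext}^2_{\Sigma^I}(Y,Y)$ is torsion. Decompose $Y=\bigoplus Y_c$ according to the summand $\tau_c$ of the $j$-th factor. The relation $\mathbf Lw=|w|w\mathbf L$ shows that the component $Y_c\to Y_{c'}[2]$ is torsion unless $c'=c+1$.

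On the other hand, by naturality, $\Phi(\mathbf L_{A'})$ preserves the filtration of $Y=\Phi(TA')$ induced by that of $A'$. The piece of $A'$ of weight $\mu$ contributes only when $\mu=b-\lambda-e_c$ for some $c$, and its contribution is then $\tau_c$-isotypic. The integer $h(b-\lambda-e_c)$ increases with $c$. So the steps of this filtration are the $Y_1\oplus\dots\oplus Y_c$, and the components $Y_c\to Y_{c+1}[2]$ vanish. This proves the claim.

*Step 3: computation of $\vartheta(F_{A_\lambda})$.* Torsion terms do not contribute, so we may replace each $\mathbf L_j$ by $\pm\sum_i\kappa_i(\mathsf s_{ij})$. After expansion, the terms are indexed by the maps $j\mapsto i(j)$ from the set of the $a$ Lefschetz factors to $I$. Only bijections contribute, because $\Sigma$ has no cohomology in degree greater than two.

In terms of matrix units, $\mathsf s_{ij}=\sum\varepsilon_{v'v}\otimes\varepsilon_{vv'}$. On the leg $i$, the operation $\operatorname{tr}(\mathrm{pr}\circ-\circ\iota)$ sends $\kappa(\varepsilon_{v'v})$ to $\operatorname{tr}(E_{c(i)}\varepsilon_{v'v})\,\omega$. So, for a given bijection, the effect is to substitute $E_{c(i(j))}$ for $\mathbf L_j$. The elements of $W$ act through $\tilde\sigma$, by (4). Each assignment $j\mapsto c$ with multiplicities $\beta$ comes from exactly $|\mathfrak S|$ bijections. Therefore $\vartheta(F_{A_\lambda})=\pm|\mathfrak S|F_\beta$. ∎

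### 3.3 From the trivial bundle to very unstable bundles

**3.3.1** *Symmetric powers.* Consider the space of inclusions $\mathcal E\subset\mathcal E'$ of colength $D$ at $x$, for bundles of rank $n'$. By the Hermite normal form, it meets the semi-infinite orbits in affine cells, one for each weight of $\operatorname{Sym}^D$, of the expected dimension. By [FS, VI.6.4, VI.7.7], its shifted constant sheaf is therefore the Satake sheaf of a lattice $U_D$ in the rational $D$-th symmetric power.

We normalize this lattice on the highest weight line. Then $\Gamma^D\subset U_D\subset\operatorname{Sym}^D$, where $\Gamma^D$ is spanned by the monomials multiplied by their multinomial coefficients. We put $U_D=0$ for $D<0$.

Say that $A$ is a *$\gamma$-retract* of $A'$ if multiplication by $\varpi^\gamma$ on $A$ factors through $A'$.

**Lemma.** *For fixed $n'$, the representation $\det^D$ is an $O(\log D)$-retract of $U_D^{\otimes n'}$.*

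*Proof.* View $(\operatorname{Sym}^D)^{\otimes n'}$ as a space of polynomials in a square matrix $z$. It contains $\det(z)^D$. The equivariant linear form $\det(\partial)^D/(D!)^{n'}$ is integral on $(\Gamma^D)^{\otimes n'}$. By Cayley's identity, its value on $\det(z)^D$ is $\prod_{j<n'}\binom{D+j}j$, which has valuation $O(\log D)$. By Kummer's theorem, multinomial coefficients with $n'$ parts also have valuation $O(\log D)$. ∎

**3.3.2** *A substitute for the Koszul complex.* In the next lemma, $\mathrm{Eis}$ refers to a parabolic subgroup with two blocks.

**Lemma.** *The object $\mathrm{Eis}(B'\boxtimes T_{U_D}B'')$ is obtained from shifts of the objects*
$$T_{U_{D-j}}\mathrm{Eis}(T_{\wedge^j}B'\boxtimes B''),\qquad 0\le j\le n,$$
*by a number of cones bounded in terms of $n$ alone.*

*Proof.* Let $\mathcal Z$ classify a subbundle $\mathcal E_1\subset\mathcal E$ and an inclusion $\mathcal E\subset\mathcal E'$ of colength $D$ at $x$. A complex on $\mathcal Z$ defines an object of $\mathcal D$: tensor it with the pullback of $B'\boxtimes B''$, and push forward to $\mathcal E'$. Let $\mathcal Z_j$ be the stratum where the kernel of $\mathcal E_1|_x\to\mathcal E'|_x$ has dimension $j$.

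On $\mathcal Z_0$, the sheaf $\mathcal E_1$ is a subbundle of $\mathcal E'$, and giving $\mathcal E$ amounts to giving $\mathcal E/\mathcal E_1\subset\mathcal E'/\mathcal E_1$. So $\Lambda_{\mathcal Z_0}$ defines a shift of $\mathrm{Eis}(B'\boxtimes T_{U_D}B'')$.

Let $f_j:\tilde{\mathcal Z}_j\to\mathcal Z$ classify a $j$-dimensional subspace of the kernel. This amounts to a factorization $\mathcal E\subset\mathcal E''\subset\mathcal E'$ in which $\mathcal E''$ is induced by a minuscule modification of $\mathcal E_1$ of length $j$. By the proof of Lemma 3.1.1, $f_{j*}\Lambda$ defines a shift of the $j$-th object of the statement.

The map $f_j$ is proper, and over $\mathcal Z_{j'}$ it is a bundle of Grassmannians of $j$-planes in $j'$-space. So $f_{j*}\Lambda$ vanishes on $\mathcal Z_{j'}$ for $j'<j$, and equals $\Lambda$ on $\mathcal Z_j$. For $j'>j$, its restriction is a sum of $\binom{j'}j$ shifted constant sheaves. Descending induction on $j$ now builds each $\Lambda_{\mathcal Z_j}$ from the $f_{j'*}\Lambda$ with a bounded number of cones. ∎

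**3.3.3** *Uniform nilpotence.* Fix a covariant $F$ over $\Lambda$. Say that $A\in\mathcal D$ has *type* $(\gamma,t)$ if $\varpi^\gamma F_A^{tr}$ is divisible by $\varpi^r$ for all $r\ge1$. We have the following rules.

1. If $F_A$ vanishes modulo $\varpi$, then $A$ has type $(0,1)$.
2. Shifts and Hecke functors preserve the type, by (2).
3. A $\gamma'$-retract of an object of type $(\gamma,t)$ has type $(\gamma+\gamma',t)$.
4. In a triangle $A'\to A\to A''$, the sum of types of $A'$ and $A''$ is a type of $A$.

For the last rule, work modulo $\varpi^r$. A natural transformation which vanishes on $A'$ gives a map out of $A$ factoring through $A''$. By naturality, this map is killed by any natural transformation which vanishes on $A''$.

Define $\lambda(D)$ by $\lambda(D)_c=(c-1)n_cD$. Its consecutive slopes differ by $D$.

**Proposition.** *Suppose that $A_0$ has some type. Then $A_{\lambda(D)}$ has type $(O(\log D),t)$, with $t$ independent of $D$.*

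*Proof.* Choose an element of $\Lambda[W]$ acting on the $\tau_c$ by pairwise distinct scalars. It splits the filtration (3) of $TA_\mu$ once $\varpi$ is inverted in the groups of morphisms. So $A_{\mu+e_c}$ is a $\gamma$-retract of $TA_\mu$ for some $\gamma$. By induction, each $A_\mu$ with $\mu\in\mathbb N^m$ has some type.

Put $A^c_\mu=\mathrm{Eis}(B^c_{\mu_c}\boxtimes\dots\boxtimes B^m_{\mu_m})$. Call a family of objects *$c$-bounded* if its members are obtained, by a bounded number of cones, from shifts of objects
$$T_{U_{D_1}}\cdots T_{U_{D_s}}A^c_\mu,$$
where $s$ and $\mu\ge0$ are bounded and the $D_i$ are arbitrary. By the first paragraph and rules 2 and 4, the members of a $1$-bounded family have a common type.

If a family $(Q)$ is $(c+1)$-bounded, then the family $(\mathrm{Eis}(B^c_0\boxtimes Q))$ is $c$-bounded. Indeed, apply Lemma 3.3.2 $s$ times, and note that $T_{\wedge^j}B^c_i$ is a sum of at most $2^n$ shifted copies of $B^c_{i+j}$.

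Now define $Q_m=B^m_0$ and
$$Q_c=\mathrm{Eis}\big(B_0^c\boxtimes T_{U_D}^{\,n'}Q_{c+1}\big),\qquad n'=n_{c+1}+\dots+n_m.$$
As $D$ varies, the $Q_1$ form a $1$-bounded family. If we replace each $T_{U_D}^{\,n'}$ by $T_{\det^D}$, we obtain a shift of $A_{\lambda(D)}$. By Lemma 3.3.1, this object is an $O(\log D)$-retract of $Q_1$. We conclude by rule 3. ∎

**Corollary.** *If $A_0$ has some type, then $F(\tilde\xi)\equiv0$ modulo $\varpi$.*

*Proof.* Let $t$ be as in the proposition. The weights involved in the hypothesis of Proposition 3.2.3 for $F^{tr}$ have size $O(r)$. So that hypothesis holds for $\lambda(D)$ when $D$ is a large constant multiple of $r$. It follows that $\varpi^\gamma F(\tilde\xi)^{\otimes tr}$ is divisible by $\varpi^r$, with $\gamma=O(\log r)$. For $r$ large we have $\gamma<r$. Hence a tensor power of $F(\tilde\xi)$ vanishes modulo $\varpi$, and so does $F(\tilde\xi)$. ∎

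## 4 Proof of the main theorem

We fix $\pi=Z(\mathfrak m)$.

### 4.1 The rank inequalities

**4.1.1 Theorem.** *If $\pi^\vee\otimes k_{(\sigma,L)}$ is a subquotient of $\mathbb H$, then the inequalities (1) hold.*

*Proof.* We may assume that $j$ is at most the maximal length of a segment of $\mathfrak m$. Put $G'=\mathrm{GL}_{n-l_1-\dots-l_j}(K)$, and
$$B'=C_c^\infty(G'),\qquad B''=\mathcal W_{l_j}\times\dots\times\mathcal W_{l_1},\qquad A=B'\times B''.$$
The representation $A$ is compactly induced from a character of a unipotent subgroup. The functor $-\otimes_GA$ is the iterated derivative of orders $l_1,\dots,l_j$.

Apply Fact 2.1.1 to $\pi^\vee=Z(\mathfrak m^\vee)$, and use 2.2.3. We obtain a non-zero subquotient of $\mathbb H(A)$ on which $S$ acts through $(\sigma,L)$, and on which the excursion operators of $B'$ act through
$$\sigma'=\sigma^{\rm ss}(\pi)/\ker L(\pi)^j.$$
Indeed, the action through $B'$ sees the contragredient of the derivative, and duality exchanges the last and the first terms of segments. We must show that $\operatorname{rk}(L^j|\sigma_\tau)\le\dim\sigma'_\tau$.

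By Lemma 3.1.1 and Proposition 2.3.1, $TB''$ has a filtration with $j$ steps, and $\mathbf L$ vanishes on its graded pieces. So $\mathbf L^j=0$ on $TB''$. This settles the case where $G'$ is trivial.

In general, write $\times$ for $\mathrm{Eis}$ as well, and suppress the shifts. The Tate twist of Lemma 3.1.1 cancels the normalization of induction. We get a triangle
$$B'\times TB''\to TA\to TB'\times B''.$$
The operator $\mathbf L^j$ vanishes on the first term, so it factors through the third. The same holds with $B'$ replaced by any object. By naturality and induction on $a$, the operator $(\mathbf L^j)^{\otimes a}$ on $T^aA$ factors through the last graded piece
$$T^aA\to T^aB'\times B''.$$
This map is equivariant for $W^a$ and for the symmetric group.

Let $\mathrm{Alt}$ be the alternating sum of the permutations, and let $z\in k[W]$. Let $\chi_z$ be the characteristic polynomial of $\wedge^az$ on the $a$-th exterior power of the universal representation for $G'$. Its coefficients are excursion operators. By (b) and the Cayley–Hamilton theorem, $\chi_z(z^{\otimes a})\,\mathrm{Alt}$ vanishes on $T^aB'$. Therefore
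$$(\mathbf L^j)^{\otimes a}\,z^{\otimes a}\,\chi_z(z^{\otimes a})\,\mathrm{Alt}=0\quad\text{on }T^aA.$$
Applying $\mathbb T$ gives a matrix identity, which we evaluate on our subquotient.

Take $a=\dim\sigma'_\tau+1$, and choose $z$ acting on $\sigma\oplus\sigma'$ as the $\tau$-isotypic projector. Then $\wedge^a\sigma'(z)=0$, so $\chi_z$ specializes to a power of the variable. The identity becomes $(L^j\sigma(z))^{\otimes a}\,\mathrm{Alt}=0$. Its entries are the $a\times a$ minors of $L^j\sigma(z)$. So this matrix has rank less than $a$. ∎

### 4.2 Occurrence of Vignéras' parameter

Let $\mathfrak X$ be the torus over $k$ which parametrizes unramified twists $\mathfrak m_\chi$ of $\mathfrak m$, with one character for each segment.

**4.2.1 Proposition.** *Let $H$ be a small enough open pro-$p$-subgroup of $G$. If $f\in S$ kills $\mathbf 1_H$, then $f$ vanishes on the conjugacy class of $\xi(\mathfrak m_\chi)$ for every $\chi\in\mathfrak X$.*

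*Proof.* Let $M$ be as in 3.1.2. Choose an open pro-$p$-subgroup $H_M\subset M(K)$ under which the exterior product of the terms of $\mathfrak m$ has non-zero invariants. Let $\Pi$ be the parabolic induction of $\operatorname{ind}_{H_M}^{M(K)}\Lambda$. Then $\Pi\otimes k$ is finitely generated and projective [DHKM, Cor. 1.5]. For $H$ small, it is therefore a summand of a finite sum of copies of $\operatorname{ind}_H^Gk$. This condition does not depend on $\chi$.

Fix $\chi$, and apply 3.1.2 to $\mathfrak m_\chi$. We may assume that $f$ is homogeneous. Let $F$ be given by Lemma 2.2.4. Then $\Pi$ has type $(0,1)$.

Let $\Gamma\simeq\mathbb Z^m$ be the central subgroup of $M(K)$ generated by a uniformizer in each block. Let $\zeta$ be the character by which it acts on $\boxtimes\rho_c$. The representation $\operatorname{ind}_{H_M\Gamma}^{M(K)}\zeta$ has a finite Koszul resolution by finite sums of copies of $\operatorname{ind}_{H_M}^{M(K)}\Lambda$. So its parabolic induction has some type.

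After inverting $\ell$, the cuspidal representation $\boxtimes\rho_c$ is a summand of $\operatorname{ind}_{H_M\Gamma}^{M(K)}\zeta$. Both are finitely generated, so we can clear denominators, and $\boxtimes\rho_c$ is a $\gamma$-retract of it for some $\gamma$. Hence $A_0$ has some type. By Corollary 3.3.3, the function $g\mapsto f(g^{-1}\xi(\mathfrak m_\chi)g)$ is zero. ∎

**4.2.2 Theorem.** *If $\xi$ lies in the closure of the class of $\xi(\mathfrak m)$, then $\pi^\vee\otimes k_\xi$ is a subquotient of $\mathbb H$.*

*Proof.* Take $H$ as in 4.2.1 and such that $\pi^H\neq0$. Let $\mathcal H$ be its Hecke algebra, and put
$$\mathcal R=(\mathcal H\otimes S)\mathbf 1_H\subset\mathbb H^H.$$
The algebra $\mathcal H$ is finite over the algebra of excursion operators [DHKM, proof of Thm 1.2]. By 2.2.3, $\mathcal R$ is therefore a finitely generated $S$-module. Its annihilator in $S$ is that of $\mathbf 1_H$. Let $\mathcal J$ be its annihilator in $\mathcal H\otimes S$.

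Let $\xi'$ be conjugate to some $\xi(\mathfrak m_\chi)$. By 4.2.1 and Nakayama's lemma, $\mathcal R\otimes_Sk_{\xi'}$ is non-zero and finite dimensional. So $\mathcal R$ has a quotient $(\pi'^\vee)^H\otimes k_{\xi'}$ with $\pi'$ irreducible. Then $\pi'^\vee\otimes k_{\xi'}$ is a subquotient of $\mathbb H$.

Suppose that the segments of $\mathfrak m_\chi$ lie on distinct lines. Lines are finite, so this holds on a dense open subset of $\mathfrak X$. By Theorem 4.1.1, $\pi'$ has the same supercuspidal support as $\mathfrak m_\chi$. Moreover, for each segment $(\rho\nu^a,\dots,\rho\nu^b)$ of $\mathfrak m_\chi$, the operator $L(\pi')^{b-a}$ is non-zero on the $\tau(b)$-isotypic part. So a segment of $\pi'$ contains this segment. Counting dimensions on the line, they are equal. Hence $\pi'=Z(\mathfrak m_\chi)=\mathrm I(\mathfrak m_\chi)$.

Thus, for each $g\in\hat G(k)$ and for $\chi$ in a dense subset of $\mathfrak X$, the ideal $\mathcal J$ kills
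$$(\mathrm I(\mathfrak m_\chi)^\vee)^H\otimes k_{g\xi(\mathfrak m_\chi)g^{-1}}.$$
These modules form an algebraic family over $\mathfrak X$, so this remains true at $\chi=1$. In particular, $\mathcal J$ kills $(\pi^\vee)^H\otimes k_\xi$ for every $\xi$ conjugate to $\xi(\mathfrak m)$. This is a closed condition on $\xi$, so it holds on the closure of the class.

Finally, $\mathcal R$ is finitely generated over the central subring $S$. So $(\mathcal H\otimes S)/\mathcal J$ embeds in a finite sum of copies of $\mathcal R$, and every simple module killed by $\mathcal J$ is a subquotient of $\mathcal R$. Hence $(\pi^\vee)^H\otimes k_\xi$ is a subquotient of $\mathbb H^H$, and $\pi^\vee\otimes k_\xi$ is a subquotient of $\mathbb H$. ∎

**4.2.3** *End of the proof.* Theorem 4.2.2 is the "if" part of the main theorem. The "only if" part follows from Theorem 4.1.1 and paragraph 2.1.2. ∎

**4.2.4** *Remark on nilpotent singular support.* Pairs are the points, over semisimple parameters, of the stack of singularities of $\mathrm{Par}$ [FS, VIII.2]. Modulo $\ell$, they need not be nilpotent. Every nilpotent pair is of the form $\xi(\mathfrak m)$. So the theorem shows that a pair occurs in $\mathbb H$ together with some irreducible representation exactly when it is nilpotent. This is the support condition which Fargues and Scholze impose on the spectral side of their integral conjecture, obtained here on the side of $\mathrm{Bun}_n$.
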